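\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}
\title{Log terminal singularities are locally rationally connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a curve germ on a kawamata log terminal variety, with no branch in the singular locus, lies on a finite image of a smooth surface germ whose punctured part avoids the singular locus. Among $\Q$-Gorenstein varieties, this property characterises the kawamata log terminal ones.
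\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

Hacon and M\textsuperscript{c}Kernan \cite{HM07} proved Shokurov's conjecture that the fibres of a resolution of a kawamata log terminal (klt) variety are rationally chain connected. Their guiding principle was that curves on klt varieties should behave much as they do on smooth ones. Chain connectedness of the fibres captures only part of this principle. It holds for many singularities which are not klt, and it does not tell us how to move a curve away from the singular locus.

For surfaces there is an exact statement: a germ is klt if and only if it is a finite image of $(\C^2,0)$, see \cite{Brieskorn68} and \cite{KM98}. In higher dimensions a klt germ need not be a finite image of a smooth one. We show that the statement survives in the following form:

\textit{A normal $\Q$-Gorenstein variety $X$ is klt if and only if every curve germ at a singular point, with no branch in $\Sing X$, lies on the image of a map $(\C^2,0)\to X$ which sends only the origin to $\Sing X$.}

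Here are the precise statements.

\begin{definition}\label{d_wedge}
Let $X$ be a variety, let $x\in X$, and let $Z$ be a closed subset which contains $x$ and $\Sing X$. A \textbf{$Z$-wedge} at $x$ is a holomorphic germ $\phi\colon(\C^2,0)\to(X,x)$ such that $\phi^{-1}(Z)=\{0\}$. Such a germ is finite, so that its image is a surface germ. A curve germ \textbf{lies on} $\phi$ if it is contained in this image.
\end{definition}

If $X$ is the cone over a projective manifold $V$ and $Z$ is the vertex, then a homogeneous $Z$-wedge is a rational curve in $V$. So our main theorem is a local form of the statement that finitely many points can be joined by a single rational curve in the smooth locus.

\begin{theorem}\label{t_main}
Let $(X,\Delta)$ be a klt pair, let $x\in X$, and let $Z$ be a closed subset of codimension at least two which contains $x$ and $\Sing X$.

Then every analytic curve germ $(\Gamma,x)\subset X$ with no branch in $Z$ lies on a $Z$-wedge.
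\end{theorem}

There is no restriction on the number of branches or on their singularities, and the singularity of $X$ need not be isolated. The theorem has a converse:

\begin{corollary}\label{c_char}
Let $X$ be a normal variety such that $K_X$ is $\Q$-Cartier, and let $Z=\Sing X$. The following are equivalent.
\begin{enumerate}
\item $X$ is klt.
\item Every curve germ at a point of $Z$, with no branch in $Z$, lies on a $Z$-wedge.
\item Every irreducible such germ lies on a $Z$-wedge.
\item For every arc $\gamma$ not contained in $Z$ there is an $N>0$ such that $\gamma(t^N)$ is a limit of holomorphic discs in $X-Z$.
\end{enumerate}
\end{corollary}

The main step towards \eqref{t_main} is a moving lemma. On a smooth variety any disc can be pushed off a subset of codimension two. The same holds on a klt variety, after a ramified reparametrisation whose degree does not depend on the disc. We need, and prove, the orbifold version.

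\begin{theorem}\label{t_move}
Let $(Y,B+\Delta)$ be a klt pair, where $B=\sum(1-1/b_i)B_i$, the $b_i\geq2$ are integers and $\Delta\geq0$. Let $Z$ be a closed subset of codimension at least two which contains $\Sing Y$.

Then there is an integer $N>0$ with the following property. If $\gamma$ is an arc not contained in $Z\cup\Supp B$, then $\gamma(t^N)$ is a limit of holomorphic discs in $Y-Z$, all of whose contact orders with $B_i$ are divisible by $b_i$.
\end{theorem}

There is also a version of \eqref{t_main} for Fano fibrations:

\begin{corollary}\label{c_fano}
Let $(X,\Delta)$ be a klt pair and let $f\colon X\to S$ be a projective morphism such that $f_*\OO_X=\OO_S$, $\dim X>\dim S$ and $-(K_X+\Delta)$ is $f$-ample. Let $Z\supset\Sing X$ be closed of codimension at least two. Suppose we are given finitely many arcs which are centred on one fibre $f^{-1}(s)$ and are not contained in $Z$.

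Then there is a meromorphic germ $\phi\colon(\C^2,0)\dashrightarrow X$, holomorphic with values in $X-Z$ away from the origin, such that $f\circ\phi$ is holomorphic and the image of every punctured neighbourhood of the origin contains the given punctured arcs.
\end{corollary}

To compare \eqref{t_main} with Shokurov's conjecture, let $g\colon W\to X$ be a resolution. Choose $Z$ to contain the image of the exceptional locus, and take general arcs through any given points of $g^{-1}(x)$. Their images lie on a wedge $\phi$. Resolving $g^{-1}\circ\phi$ by blowing up points gives a tree of rational curves in $g^{-1}(x)$ through the given points. Thus the chains of \cite{HM07} can be taken to be images of exceptional curves of a smooth surface, and in this form their existence is equivalent to being klt.

This is not an independent proof of the results of \cite{HM07}, and we do not construct rational curves from scratch. We use the theorem that the smooth locus of a klt Fano variety is rationally connected. It is due to Keel and M\textsuperscript{c}Kernan \cite{KMc99} for surfaces, and in general it is proved in the recent preprints of Z.~Xu \cite{Xu26} and of Chen and Tseng \cite{CT26}. We also take from \cite{Xu26} the idea of following the minimal model program from a resolution, and of cancelling the contact with each contracted divisor by a rational curve in a fibre, with multiplicities chosen in reverse order; see also \cite{CT26}. Those papers deform complete free curves, which may be chosen to be general. Here the arcs are prescribed and arbitrarily special, and a long sequence of deformations has to be turned into one surface through them. For this we adapt Drinfeld's proof \cite{Drinfeld02} of the theorem of Grinberg and Kazhdan \cite{GK00}. The relation between wedges and rational curves on exceptional divisors is familiar from the Nash problem \cite{LJR12}, \cite{dFD16}, and holomorphic arcs on singularities were studied in \cite{KN15}.

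The proof runs as follows. Suppose that $E$ is the exceptional divisor of a purely log terminal contraction. A free orbifold curve in a fibre of $E$ thickens to the blow up of a smooth surface germ. This surface can be made to contain any arc which meets $E$ at a general point with sufficiently divisible order, and even two arcs if $E$ is contracted to a point, see \eqref{p_wedge}. A finite dimensional model for the deformations of a disc shows that local deformations can be patched, and that a limit of discs is realised by a one parameter family, see \eqref{l_limit} and \eqref{l_select}. Descending induction along the minimal model program gives \eqref{t_move}. We apply it on a plt blow up of $x$ to bring any two arcs into general position, and then smooth the node which they form. The total space of the smoothing is a cyclic quotient singularity, and this settles the case of two branches. Finally we split one highly ramified arc into several less ramified ones, and steer each of these into another branch of $\Gamma$.

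\section{Notation and conventions}

Varieties are irreducible and quasi-projective over $\C$, and closed subsets of varieties are Zariski closed. We follow \cite{KM98} and \cite{Kollar13} for klt, plt and dlt pairs and for the different. An open subset is \textit{big} if its complement has codimension at least two. A boundary is \textit{standard} if its non-zero coefficients have the form $1-1/m$, with $m\geq2$ an integer.

An \textit{arc} is a holomorphic germ $\gamma\colon(\C,0)\to X$, and its \textit{centre} is $\gamma(0)$. Its \textit{contact order} with a Cartier divisor which does not contain it is the multiplicity of the pullback at $0$. An arc is a \textit{limit} of discs $g_j$ if the $g_j$ are holomorphic on one disc about $0$ and converge there uniformly to $\gamma$. An arc lifts uniquely along a proper birational morphism which is an isomorphism over its general point.

A morphism $c$ from $\PP^1$ to a smooth variety or smooth Deligne--Mumford stack is \textit{free} if the pullback of the tangent bundle is nef, and \textit{very free} if it is ample. The source carries no stack structure. On the space of morphisms, evaluation at $0$ is smooth at a free curve, and evaluation at $(0,\infty)$ is smooth at a very free curve.

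\section{Some Examples}

The first example shows that chain connectedness of the fibres has no converse. A rational surface singularity is $\Q$-Gorenstein and its exceptional locus is a tree of rational curves. It is klt only if it is a quotient singularity.

Next, surfaces cannot be replaced by threefolds in \eqref{t_main}. Let $X$ be the cone over the Segre embedding of $(\PP^1)^{n-1}$, where $n\geq3$. It is klt. Suppose that $\phi\colon(\C^3,0)\to X$ sends the origin, and only the origin, to the vertex. The induced meromorphic maps to $\PP^1$ are holomorphic, since their indeterminacy loci are empty or of codimension two. So $\phi$ lifts to the blow up of the vertex. But then the inverse image of the vertex is a divisor, a contradiction.

Finally, the ramification in \eqref{t_move} is necessary, even when the link is simply connected. Let $X\subset\C^4$ be the cone over a smooth cubic surface, and let $v\in X$ represent a point which lies on none of the $27$ lines. Suppose that $t\mapsto tv$ is a limit of discs in the smooth locus. By \eqref{l_select} below there is a wedge with $\phi(t,0)=tv$. We may assume that the first coordinate of $v$ is $1$ and, changing coordinates on $\C^2$, that the first coordinate of $\phi$ is $t$. Write $\phi(0,s)=s^\ell w+\cdots$, with $w\neq0$. Then $v$ and $w$ are independent. If $t$ and $s$ have weights $\ell$ and $1$, the initial form of $\phi$ is $tv+s^\ell w$, and it takes values in $X$. This gives a line through $v$, a contradiction.

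\section{Rational curves and wedges}

Our source of rational curves is the following result, see \cite[Corollary 1.2]{Xu26} and \cite[Corollary 6.2]{CT26}.

\begin{theorem}[Z.~Xu, Chen--Tseng]\label{t_xu}
Let $P$ be a projective klt variety of positive dimension such that $-K_P$ is ample. Then the smooth locus of $P$ contains a very free rational curve.
\end{theorem}

We first put this in the form we need.

\begin{lemma}\label{l_orbifold}
Let $(F,B+\Delta)$ be a projective klt pair of positive dimension, such that $B=\sum(1-1/r_i)B_i$ is standard, $\Delta\geq0$ and $-(K_F+B+\Delta)$ is ample. Let $F^\circ$ be a big open subset on which $F$ and $\Supp B$ are smooth, and let $\cF\to F^\circ$ be the root stack of order $r_i$ along $B_i$.

Then $\cF$ contains a very free rational curve.
\end{lemma}
\begin{proof}
We may assume that $F$ is $\Q$-factorial, by passing to a small $\Q$-factorialisation and adding a small effective divisor to $\Delta$ to restore ampleness. Set $A=\sum B_i/r_i$. Let $p\colon P\to F$ be obtained by gluing
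$$
\Spec_F\bigoplus_{a\geq0}\OO_F(\lfloor aA\rfloor)\qquad\text{and}\qquad\Spec_F\bigoplus_{a\leq0}\OO_F(\lfloor aA\rfloor),
$$
and let $S_0$ and $S_\infty$ be the two zero sections. Over an open subset on which $rA$ is principal we have $P=(\tilde F\times\PP^1)/\mu_r$. Here $\tilde F$ is the associated cyclic cover, whose canonical divisor is the pullback of $K_F+B$. The action of $\mu_r$ on the product is free in codimension one. It follows that $p^*B_i$ is divisible by $r_i$, that
$$
K_P+S_0+S_\infty=p^*(K_F+B),
$$
and that $(P,(1-\eta)(S_0+S_\infty)+p^*\Delta)$ is klt for $0<\eta\leq1$. As $S_0+S_\infty$ is $p$-ample, this pair is log Fano for small $\eta$. Since $p$ is equidimensional, the smooth locus $P^\circ$ of $p^{-1}(F^\circ)$ is big in $P$. By divisibility, $p$ lifts to a dominant morphism $P^\circ\to\cF$.

By \cite{BCHM10}, a small $\Q$-factorialisation of $P$ is a Mori dream space, so it has a birational contraction to its anticanonical model $P'$. The variety $P'$ is klt, because a klt boundary $\Lambda$ with $K_P+\Lambda\sim_\Q0$ pushes forward to a crepant one. A big open subset of $P'$ is isomorphic to an open subset of $P^\circ$. A very free curve can be moved off a subset of codimension two \cite[II.3.7]{Kollar96}, so \eqref{t_xu} gives a very free curve in $P^\circ$ through a general point. Along this curve $T_P\to T_\cF$ is generically surjective, and so its image in $\cF$ is very free.
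\end{proof}

\begin{proposition}\label{p_wedge}
Let $\rho\colon V\to V'$ be a projective birational morphism of normal $n$-folds which contracts a prime divisor $E$. Suppose that $(V,E+\Theta+\Delta)$ is plt with reduced part $E$, where $\Theta=\sum(1-1/m_j)D_j$ is standard and $\Delta\geq0$, and that $-E$ and $-(K_V+E+\Theta+\Delta)$ are $\rho$-ample. Let $R\subset V$ be a closed subset such that $\dim(R\cap E)\leq n-3$ and $U=V-(E\cup R)$ is smooth.

Then there are an integer $k\geq2$ and a dense open subset $E^*\subset E-(R\cup\Supp\Theta)$, along which $V$ and $E$ are smooth, with the following properties.
\begin{enumerate}
\item Let $\delta_1$ be an arc centred in $E^*$, whose contact order with $E$ is a positive multiple of $k$. Then there is a holomorphic map $\psi$ from a punctured ball in $\C^2$ to $U$, such that $\psi(u,0)=\delta_1(u)$, every $\psi^*D_j$ is divisible by $m_j$, and $\rho\circ\psi$ extends holomorphically to the ball.
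\item If $\rho(E)$ is a point, there is a dense open subset $\Omega\subset E^*\times E^*$ as follows. If $\delta_1$ and $\delta_2$ have contact order $k$ and their centres form a point of $\Omega$, then we may arrange in addition that $\psi(0,v)=\delta_2(v)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textit{Step 1. A smooth stack.} We shall remove from $V$ closed subsets which meet $E$ in dimension at most $n-3$, beginning with $R$. The pair $(V,\Theta+\Delta)$ is klt, so after such a removal $V$ has quotient singularities \cite[\S9]{GKKP11}. It is then the coarse space of a smooth Deligne--Mumford stack with no stabilisers in codimension one. The pullback of $E+\Theta$ to this stack is plt. So the pullback of $E$ is normal, and the restriction of $\Theta$ to it has coefficients less than one. As the coefficients of $\Theta$ are at least $1/2$, at most one branch of $\Theta$ passes through each of its codimension one points, and does so transversally.

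After a further removal we take the root of order $m_j$ along each $D_j$. We obtain a smooth separated stack $\cV$ in which the inverse image $\cE$ of $E$ is a smooth divisor with trivial generic stabiliser. Its coarse space is a big open subset $E^\circ$ of the normal variety $E$. Since $K_\cV+\cE$ is the pullback of $K_V+E+\Theta$, the branch divisor of $\cE\to E^\circ$ is the standard boundary $B_E=\Diff_E(\Theta)$. Shrinking once more, we may assume that $E^\circ$ and $\Supp B_E\cap E^\circ$ are smooth, and then $\cE$ is the corresponding root stack \cite{GS17}.

\textit{Step 2. Rational curves.} Let $F$ be a general fibre of the Stein factorisation of $\rho|_E$. By adjunction, $(F,\Diff_E(\Theta+\Delta)|_F)$ is a klt log Fano pair, and its boundary is at least $B_E|_F$. By \eqref{l_orbifold}, the inverse image of $F$ in $\cE$ contains a very free curve $c$. This inverse image has trivial normal bundle, so $c$ is free in $\cE$, and it is very free in $\cE$ if $\rho(E)$ is a point. Put $k=-\deg c^*\OO_\cV(\cE)>0$. Composing $c$ with a double cover, we may assume that $k\geq2$.

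Deformations of $c$ in $\cE$ have the same degree and are contracted by $\rho$. The points $c'(0)$, for free deformations $c'$, fill a dense open subset $E^*$, which we shrink so that $\cV\to V$ is an isomorphism near it and so that it misses $\Theta$. If $\rho(E)$ is a point, the pairs $(c'(0),c'(\infty))$ fill a dense open subset $\Omega$ of $E^*\times E^*$.

So in case (2) we have a free curve $c$ of degree $-k$ which joins the two centres. In case (1), if the contact order is $ek$, we take a curve through the centre, compose it with $z\mapsto z^e$, and rename $ek$ as $k$.

\textit{Step 3. A formal surface.} Let $A=\C\{u,v\}$, let $T$ be the blow up of the closed point of $\Spec A$, and let $C$ be the exceptional curve. Let $L$ be the strict transform of the $u$-axis in case (1), and of both axes in case (2). Let $T_j$ be the Cartier divisor $jC+L$. The curve $c$ and the arcs glue to a morphism $\psi_1\colon T_1\to\cV$.

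The divisors $\cE$ and $kC$, viewed as line bundles with a section, define morphisms from $\cV$ and $T$ to $[\mathbb A^1/\mathbb G_m]$. We claim that $\psi_1$ may be made a morphism over this stack. On $L$ the two sections vanish to the same order, and so they determine an isomorphism of the two line bundles. On $C$ both sections vanish and both bundles have degree $-k$, so there is an isomorphism, unique up to a scalar. Choose the scalar to obtain agreement at the first point of $C\cap L$. In case (2), replacing $\delta_2(v)$ by $\delta_2(\kappa v)$ multiplies the discrepancy at the second point by $\kappa^{\pm k}$, so we can obtain agreement there as well. We undo this at the end by rescaling $v$. This proves the claim.

The morphism $\cV\to[\mathbb A^1/\mathbb G_m]$ is smooth, with relative tangent bundle $T_\cV(-\log\cE)$. The ideal of $T_j$ in $T_{j+1}$ is $\OO_C(-jC-L)$. So the obstruction to extending a morphism over $[\mathbb A^1/\mathbb G_m]$ from $T_j$ to $T_{j+1}$ lies in
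$$
H^1\big(C,\,c^*T_\cV(-\log\cE)\otimes\OO_C(-jC-L)\big).
$$
The first factor is an extension of $c^*T_\cE$ by $\OO_C$, and so it is nef. The second has degree at least $j-2\geq-1$. Thus the group vanishes, and $\psi_1$ extends compatibly to every $T_j$.

\textit{Step 4. Convergence.} By Grothendieck's existence theorem, in the form given in \cite{HR19} for morphisms to stacks, we get a morphism $T\otimes_A\hat A\to\cV$ over $[\mathbb A^1/\mathbb G_m]$, which restricts to the given arcs on $L$. Such morphisms form a functor on $A$-algebras which is locally of finite presentation. As $A$ is excellent and henselian, Artin approximation \cite{Artin69}, \cite{Popescu86} gives one over $A$ which agrees with $c$ on $C$.

This defines a holomorphic map from a neighbourhood of $C$ in the blow up of $\C^2$ to $V-R$. The inverse image of $E$ is $C$, and the image of $C$ is contracted by $\rho$. The map factors through $\cV$, which gives the divisibility along $D_j$. Let $\psi$ be its restriction to the complement of $C$.
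\end{proof}

\section{A finite dimensional model for discs and nodes}

We treat discs and nodal curves together. Let $\cY$ be a closed analytic subset of an open subset of $\C^M\times\C^2$, with coordinates $(y,t,\epsilon)$. Let $h$ be a holomorphic function such that, wherever $h\neq0$, $\cY$ is a manifold and is submersive over the $(t,\epsilon)$-plane. A \textit{section at level $\epsilon$} is a holomorphic map $g$ from an open subset of $\C$ to $\C^M$ such that $(g(t),t,\epsilon)\in\cY$. We write $h(g)$ for $h(g(t),t,\epsilon)$, and similarly for other functions.

Let $g_\lambda$ be a holomorphic family of sections at level $0$, defined near $t=0$, where $\lambda$ runs over a ball $\Lambda$, possibly a point. Assume that $h(g_0)\not\equiv0$. Let $c$ be the codimension of $\cY$ at $g_0(t)$, for small $t\neq0$. We may choose $c$ functions $F=(F_1,\dots,F_c)$ vanishing on $\cY$, and $c$ of the coordinates $y$, such that the determinant of the corresponding Jacobian matrix $J$ is not identically zero along $g_0$. We replace $h$ by $h\det J$. Fix a small closed disc $\DD$ about $0$ on which $h(g_0)=t^d\cdot(\text{unit})$.

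Consider quadruples $\sigma=(\lambda,\epsilon,P,q)$, where $q\in\C[t]$ is monic of degree $d$ and $P\in\C[t]^M$ has degree less than $3d$. Let $\Sigma$ be the set of those, in a small neighbourhood of $o=(0,0,0,t^d)$, which satisfy
$$
h(g_\lambda+P)\equiv0\mod q,\qquad F(g_\lambda+P)\equiv0\mod q^3 .
$$
The next lemma is an analytic form of the argument of \cite{Drinfeld02}.

\begin{lemma}\label{l_model}
The set $\Sigma$ is analytic. For $\sigma\in\Sigma$ there is a section $G_\sigma$ over $\DD$, at level $\epsilon$, such that
$$
G_\sigma\equiv g_\lambda+P\mod q^2\qquad\text{and}\qquad h(G_\sigma)=q\cdot(\text{unit}).
$$
It depends holomorphically on $\sigma$, and it equals $g_\lambda$ if $\epsilon=0$ and $P=0$.
\end{lemma}
\begin{proof}
We work in the Banach algebra of continuous functions on $\DD$ which are holomorphic in the interior. The quotient and remainder on division by a power of $q$ depend holomorphically on all the data. In particular $\Sigma$ is analytic. Put $y=g_\lambda+P$. Let $e$ be the quotient of $h(y)$ by $q$, and let $r$ be the quotient of $F(y)$ by $q^3$. Near $o$, $e$ is a unit and $r$ is small.

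Since $\det J$ divides $h$, there is a holomorphic matrix $J'$ with $J'J=JJ'=h\cdot I$. We look for $G=y+q^2v$, where $v$ involves only the $c$ chosen coordinates. On $\Sigma$, Taylor's formula gives
$$
F(G)=q^3r+q^2J(y)v+q^4Q(v),
$$
where $Q$ vanishes to second order at $v=0$. Multiplying by $J'(y)/(eq^3)$, we see that $F(G)=0$ is equivalent to
$$
v+e^{-1}J'(y)\big(r+qQ(v)\big)=0 .
$$
By the implicit function theorem this equation has a unique small solution, which is holomorphic in $\sigma$ on a neighbourhood of $o$ in the ambient space and vanishes when $r=0$.

Near $g_0(t_0)$, for $0\neq t_0\in\DD$, the equations $F=0$ define $\cY$. So $G$ lies in $\cY$ for $t$ near $t_0$, and hence for all $t$. Finally $h(G)/q$ is close to $e$, and so it is a unit.
\end{proof}

Points of $\Sigma$ can be built from local data. Fix $\lambda$, and let $U_a$ be finitely many disjoint closed discs in $\DD$. Suppose we are given sections $g_a$ over $U_a$, all at the same level $\epsilon$, such that the functions $h(g_a)$ have $d$ zeros in total and none on the boundaries. Let $q$ be the monic polynomial with these zeros, and let
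$$
P(t)=\sum_a\frac1{2\pi i}\int_{\partial U_a}\big(g_a(z)-g_\lambda(z)\big)\,\frac{q(z)^3-q(t)^3}{q(z)^3\,(z-t)}\,dz .
$$
By Hermite's interpolation formula, $g_\lambda+P\equiv g_a$ modulo $q^3$ on $U_a$. We call $\sigma=(\lambda,\epsilon,P,q)$ the \textit{point associated} to the $g_a$. It depends continuously on them. If it is close to $o$ then it lies in $\Sigma$, and
\begin{equation}\tag{$*$}
G_\sigma\equiv g_a \bmod q^2\ \text{ on } U_a,\qquad h(G_\sigma)\neq0\ \text{ outside }\textstyle\bigcup U_a .
\end{equation}

We use this in two settings.

\textit{Discs.} Let $Y$ be a normal variety, let $Z\supset\Sing Y$ be closed and let $B=\sum(1-1/b_i)B_i$ be standard. A holomorphic disc in $Y$ is \textit{admissible} if it avoids $Z$, is not contained in $\Supp B$, and all its contact orders with $B_i$ are divisible by $b_i$. An arc not contained in $Z\cup\Supp B$ is \textit{movable} if it is a limit of admissible discs. To study such an arc we take $\cY=Y\times\C^2$, locally near its centre, and we take for $h$ any function which vanishes on $Z\cup\Supp B$ but not on the arc. The level plays no role.

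\textit{Nodes.} Here $B=0$. A \textit{node} is a pair of arcs $(\gamma_1,\gamma_2)$ with the same centre in $Z$, neither contained in $Z$. It is the same thing as a map from the germ $\{zw=0\}$. We may assume that $Y$ is closed in an affine space. Let $\cY$ be the set of $(a,b,t,\epsilon)$ such that
$$
f(a+bz)\equiv0\mod z^2-tz+\epsilon
$$
for all $f$ in the ideal of $Y$. Putting $w=t-z$, a section at level $\epsilon$ over $U$ is a holomorphic map
$$
\{\,zw=\epsilon,\ z+w\in U\,\}\longrightarrow Y .
$$
In particular a node is a section at level $0$. Choose $f_0$ vanishing on $Z$ but on neither arc, and let $h$ be the product of the values of $f_0(a+bz)$ at the two roots of $z^2-tz+\epsilon$. Where $h\neq0$, $\cY$ is an open subset of a Weil restriction of the smooth variety $Y-Z$, and so it is smooth over the $(t,\epsilon)$-plane. A section is \textit{admissible} if $\epsilon\neq0$ and the corresponding map avoids $Z$. A node is \textit{smoothable} if it is a limit of admissible sections whose levels tend to zero.

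In both settings, \textit{if the $g_a$ are admissible then so is $G_\sigma$}. Indeed by $(*)$ there is something to check only at the roots of $q$, and there $G_\sigma$ and $g_a$ take the same value. At such a point a local equation of $B_i$ divides $h$. So the contact order of $g_a$ with $B_i$ is at most the order of $q$, and it is determined modulo $q^2$.

\begin{lemma}\label{l_limit}
\begin{enumerate}
\item Let $g$ be an arc not contained in $Z\cup\Supp B$. If $g$ is a limit of discs all of whose germs are movable, then $g$ is movable.
\item Let $g$ be a node. Suppose that it is a limit of smoothable nodes $(\gamma_{1,j},\gamma_{2,j})$, such that the germs of $\gamma_{i,j}$ at all points $t\neq0$ are movable. Then $g$ is smoothable.
\end{enumerate}
\end{lemma}
\begin{proof}
Form $\Sigma$ for $g$, with $\Lambda$ a point, and let $g_j$ be the approximating sections. For large $j$, $h(g_j)$ has $d$ zeros in $\DD$, and the associated points $\sigma_j$ tend to $o$.

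Fix $j$. On a small disc around each zero of $h(g_j)$ we may approximate $g_j$ by an admissible section. In case (2) we must use a common level. Now $t=0$ is one of the zeros, and near $(t_0,0)$, for $t_0\neq0$, evaluation at the two roots identifies $\cY$ with the trivial family with fibre $Y\times Y$. So at the other zeros we are free to use the level chosen at $t=0$.

The point $\sigma$ associated to these local sections is as close to $\sigma_j$ as we please, and $G_\sigma$ is admissible. Since $G_\sigma$ tends to $g$ as $\sigma$ tends to $o$, we are done.
\end{proof}

Suppose now that $B=0$, and let $\Sigma^\circ$ be the set of $\sigma$ such that $G_\sigma$ is admissible. Its complement in $\Sigma$ is analytic. Indeed $G_\sigma$ can meet $Z$ only over a root of $q$, and the projection $\{(\sigma,t)\mid q(t)=0\}\to\Sigma$ is finite.

\begin{lemma}\label{l_select}
Suppose that $B=0$.
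\begin{enumerate}
\item Let $g_\lambda$, $\lambda\in\Lambda$, be a holomorphic family of movable arcs, such that $g_\lambda(t)\in Z$ exactly when $t=0$. After replacing $\Lambda$ by a non-empty open subset, there is a holomorphic map $\Phi(t,s,\lambda)$ to $Y$, defined for small $t$ and $s$, such that $\Phi(t,0,\lambda)=g_\lambda(t)$ and $\Phi^{-1}(Z)=\{t=s=0\}$.
\item If $(\gamma_1,\gamma_2)$ is a smoothable node, then there are $\ell>0$ and a $Z$-wedge $\phi$ such that $\phi(u,0)=\gamma_1(u^\ell)$ and $\phi(0,v)=\gamma_2(v^\ell)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $q_\lambda$ be the monic polynomial of the zeros of $h(g_\lambda)$ in $\DD$. The points $\beta(\lambda)=(\lambda,0,0,q_\lambda)$ form a copy of $\Lambda$ in $\Sigma-\Sigma^\circ$. Approximating $g_\lambda$ by an admissible disc near $t=0$, and keeping $g_\lambda$ near the other zeros, we see that they lie in the closure $\bar\Sigma$ of $\Sigma^\circ$. This closure is analytic.

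Take a resolution of $\bar\Sigma$ on which the inverse images of $\beta(\Lambda)$ and of $\bar\Sigma-\Sigma^\circ$ are divisors with simple normal crossings. Some component of the first is submersive over $\beta(\Lambda)$ at a point which lies on no other component of the second. Choose a local section of this submersion and move it transversally. We get a holomorphic map $\sigma(s,\lambda)$ to $\Sigma$, such that $\sigma(0,\lambda)=\beta(\lambda)$ and $\sigma(s,\lambda)\in\Sigma^\circ$ for $s\neq0$. Put $\Phi(t,s,\lambda)=G_{\sigma(s,\lambda)}(t)$.

(2) In the same way there is an arc $\sigma(s)$ in $\Sigma$, centred at $o$, which lies in $\Sigma^\circ$ for $s\neq0$. After changing the parameter its level is $\epsilon=s^\ell$. The sections $G_{\sigma(s)}$ define a holomorphic map from the surface germ $\{zw=s^\ell\}$ to $Y$, which restricts to the node on $s=0$ and sends only the origin to $Z$. Compose it with $(u,v)\mapsto(z,w,s)=(u^\ell,v^\ell,uv)$.
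\end{proof}

\section{Proof of \eqref{t_move}}

\begin{proof}[Proof of \eqref{t_move}]
We must show that $\gamma(t^N)$ is movable. We may add the singular locus of $\Supp B$ to $Z$. A small $\Q$-factorialisation is an isomorphism over $Y-Z$, so we may assume that $Y$ is $\Q$-factorial, and then that $\Delta=0$.

Let $\pi\colon W\to Y$ be a projective resolution which is an isomorphism over $Y-Z$, such that $D=\pi^{-1}(Z)=\sum D_i$ is a divisor and $D+B_W$ has simple normal crossings support. Subscripts such as $W$ denote strict transforms. We have
$$
K_W+B_W+D=\pi^*(K_Y+B)+\sum a_iD_i,\qquad a_i>0 .
$$
For small $\eta>0$ the pair $(W,B_W+D-\eta\sum a_iD_i)$ is klt, and its log canonical divisor is numerically $(1-\eta)\sum a_iD_i$ over $Y$. By \cite{BCHM10}, a minimal model program with scaling for this pair over $Y$ terminates. By the negativity lemma it contracts every $D_i$. It is also a $(K_W+B_W+D)$-minimal model program, so that the transform of $(W,B_W+D)$ is $\Q$-factorial and dlt at every step. Number the $D_i$ in the order in which they are contracted.

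\textit{Claim. For each $i$ there are an integer $m_i\geq2$ and a dense open subset $D_i^*\subset D_i$, disjoint from the other components of $D+B_W$, with the following property. If an arc is centred in $D_i^*$ and its contact order with $D_i$ is a positive multiple of $m_i$, then its image in $Y$ is movable.}

We use descending induction on $i$. Let $\rho\colon V\to V'$ be the step which contracts the transform $E$ of $D_i$. For $j>i$ we shrink $D_j^*$ so that $W\dashrightarrow V$ is an open immersion near it, and we keep the names $D_j$ and $D_j^*$ on $V$. Put
$$
\Theta=B_V+\sum_{j>i}(1-1/m_j)D_j .
$$
Then $(V,E+\Theta)$ is dlt with irreducible reduced part, and so it is plt. The contraction $\rho$ is extremal, $-E$ is $\rho$-ample, and each $D_j$, for $j>i$, is $\rho$-nef. It follows that $-(K_V+E+\Theta)$ is $\rho$-ample.

Let $Z'$ be the inverse image of $Z$ in $V$, and let $R$ be the closure of $Z'-(E\cup\bigcup_{j>i}D_j^*)$. The components of $R$ have codimension at least two and are not contained in $E$, so that $R\cap E$ has codimension at least three in $V$. A point of $V-(E\cup R)$ lies either over $Y-Z$ or on some $D_j^*$, and so it is smooth. Thus \eqref{p_wedge} applies. Put $m_i=k$, and let $D_i^*$ be a dense open subset of $E^*$ near which $V$ and $W$ are isomorphic, disjoint from the other components.

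Given an arc $\delta$ as in the claim, let $\psi$ be the map provided by (1) of \eqref{p_wedge}. As $s\neq0$ tends to zero, the images in $Y$ of the discs $t\mapsto\psi(t,s)$ converge to the image of $\delta$. Consider the germ of one of these discs at any point. If its centre lies over $Y-Z$, then it is admissible. Otherwise its centre lies on some $D_j^*$ and its contact order is divisible by $m_j$, so that it is movable by induction. By \eqref{l_limit} the image of $\delta$ is movable. This proves the claim.

Let $N$ be a common multiple of all the $m_i$ and $b_i$. Lift $\gamma$ to $W$. Choose coordinates $x_1,\dots,x_n$ at the centre of the lift, such that the support of $D+B_W$ is $\{x_1\cdots x_l=0\}$. For $a\leq l$, the $a$th coordinate of $\gamma(t^N)$ has the form $t^{Nc_a}e_a(t)$, where $e_a$ is a unit. Replace it by
$$
(t-\eta_a)^{Nc_a}\,e_a(t)\,(1+\theta_a),
$$
and add a constant $\theta_a$ to the $a$th coordinate for $a>l$. Take the $\eta_a$ small and distinct. The new disc meets $\{x_a=0\}$, for $a\leq l$, only at $t=\eta_a$, with contact order divisible by $N$, and it meets no other component there. The point of intersection moves over an open subset of $\{x_a=0\}$ as $\theta$ varies. So for small general $\theta$ it lies in $D_i^*$, whenever $\{x_a=0\}$ is $D_i$.

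By the claim, all germs of the image of the new disc in $Y$ are movable. Letting $\eta$ and $\theta$ tend to zero and applying \eqref{l_limit}, we conclude that $\gamma(t^N)$ is movable.
\end{proof}

\section{Proof of \eqref{t_main}}

In this section, movable arcs and smoothable nodes in $X$ are taken with respect to $Z$, with $B=0$.

By \cite[Lemma 1]{Xu14} there is a projective birational morphism $f\colon Y\to X$, an isomorphism away from $x$, such that $E=f^{-1}(x)$ is a prime divisor, $-E$ is $f$-ample and $(Y,E+\Delta_Y)$ is plt. As $(X,\Delta)$ is klt, $-(K_Y+E+\Delta_Y)$ is also $f$-ample. Let $R$ be the closure of $f^{-1}(Z)-E$, so that $Y-(E\cup R)=X-Z$. We apply \eqref{p_wedge} with $\Theta=0$, and obtain $k$, $E^*$ and $\Omega$.

\begin{lemma}\label{l_general}
Let $\delta_1$ and $\delta_2$ be arcs centred in $E^*$, whose contact orders with $E$ are positive multiples of $k$. Then $f\circ\delta_1$ and $f\circ\delta_2$ are movable, and they form a smoothable node.
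\end{lemma}
\begin{proof}
They are movable by (1) of \eqref{p_wedge}. If both contact orders are $k$ and the centres form a point of $\Omega$, then the restrictions to $\{uv=\epsilon\}$ of the map in (2) of \eqref{p_wedge} smooth the node.

In general, choose coordinates at the centre of $\delta_i$ in which $E=\{x_1=0\}$. The first coordinate of $\delta_i$ is $t^{e_ik}$ times a unit. Replace $t^{e_ik}$ by $t^k(t-\eta)^{(e_i-1)k}$, with $\eta\neq0$ small, and add small general constants to the other coordinates. The new arcs have contact order $k$ at $t=0$ and their centres form a point of $\Omega$. So their images form a smoothable node. Their germs at other points either avoid $E\cup R$, or are centred in $E^*$ with contact order divisible by $k$, and so have movable images. Now apply (2) of \eqref{l_limit}.
\end{proof}

\begin{lemma}\label{l_two}
Let $\gamma_1$ and $\gamma_2$ be arcs centred at $x$ and not contained in $Z$. Then there are $\ell>0$ and a $Z$-wedge $\phi$ such that $\phi(u,0)=\gamma_1(u^\ell)$ and $\phi(0,v)=\gamma_2(v^\ell)$.
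\end{lemma}
\begin{proof}
Apply \eqref{t_move} to the klt pair $(Y,(1-1/k)E+\Delta_Y)$ and to the closed subset $R\cup(E-E^*)$, which has codimension at least two and contains $\Sing Y$. We find that the lift of $\gamma_i(t^N)$ is a limit of discs $g_{i,j}$ which avoid $R$ and meet $E$ only in $E^*$, with contact orders divisible by $k$.

The lift is centred on $E$, and a multiple of $E$ is Cartier. So by Hurwitz's theorem there are points $t_{i,j}\to0$ such that $g_{i,j}(t_{i,j})\in E$. Hence the arcs $f\circ g_{i,j}(t+t_{i,j})$, for $i=1,2$, form nodes centred at $x$, which converge to $(\gamma_1(t^N),\gamma_2(t^N))$. By \eqref{l_general} these nodes are smoothable, and their germs at $t\neq0$ are movable. By \eqref{l_limit} the limit is smoothable, and we may apply (2) of \eqref{l_select}.
\end{proof}

\begin{proof}[Proof of \eqref{t_main}]
Let $\Gamma_0,\dots,\Gamma_r$ be the branches of $\Gamma$, and let $\gamma_i$ be the normalisation of $\Gamma_i$. If $r=0$ we are done by \eqref{l_two}, so suppose that $r\geq1$. By \eqref{l_two} there are $Z$-wedges $\phi_1,\dots,\phi_r$ such that
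$$
\phi_i(u,0)=\gamma_0(u^\ell),\qquad\phi_i(0,v)=\gamma_i(v^\ell).
$$
We may use the same $\ell$ for all $i$, after raising $u$ and $v$ to suitable powers.

Form the model $\Sigma$ for the arc $g(t)=\gamma_0(t^{r\ell})$, using a function $h$ which vanishes on $Z\cup\Gamma_1\cup\dots\cup\Gamma_r$ but not on $\Gamma_0$. Let $\Sigma'$ be the set of $\sigma$ such that, for every $i\geq1$, $G_\sigma$ sends some root of $q$ to $\Gamma_i$. It is a closed analytic subset of $\Sigma$. We claim that $o$ is in the closure of $\Sigma'\cap\Sigma^\circ$.

Take small distinct numbers $\eta_1,\dots,\eta_r$, and put
$$
u_\eta(t)=\prod_i(t-\eta_i),\qquad g_\eta(t)=\gamma_0\big(u_\eta(t)^\ell\big).
$$
Then $g_\eta$ tends to $g$ as $\eta$ tends to zero, and it meets $Z$ exactly at the points $\eta_i$. Near $\eta_i$, it is the limit as $s\to0$ of the discs
$$
t\longmapsto\phi_i\big(u_\eta(t),s\big).
$$
For $s\neq0$ these discs avoid $Z$ and send $\eta_i$ to $\Gamma_i$. Near the remaining zeros of $h(g_\eta)$, if there are any, keep $g_\eta$. Let $\sigma$ be the associated point. If we take first $\eta$ and then $s$ small, it is arbitrarily close to $o$. It lies in $\Sigma^\circ$. Since $h$ vanishes on $\Gamma_i$, each $\eta_i$ is a root of $q$, and so $\sigma\in\Sigma'$ by $(*)$. This proves the claim.

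As the complement of $\Sigma^\circ$ is analytic, there is an arc $\sigma(s)$ in $\Sigma'$, centred at $o$, which lies in $\Sigma^\circ$ for $s\neq0$. Put $\phi(t,s)=G_{\sigma(s)}(t)$. Then $\phi(t,0)=g(t)$, so that $\phi$ is a $Z$-wedge whose image contains $\Gamma_0$. For $i\geq1$, the analytic set $\phi^{-1}(\Gamma_i)$ contains a point $(t,s)$ for every small $s$, and $t$ tends to zero with $s$, since it is a root of $q$. So it contains a curve through the origin. As $\phi$ is finite, this curve maps onto the germ $\Gamma_i$.
\end{proof}

\section{Proof of Corollaries}

\begin{proof}[Proof of \eqref{c_char}]
(1) implies (2) by \eqref{t_main}, and (2) clearly implies (3).

Assume (3), and let $\gamma$ be an arc not contained in $Z$. We may assume that it is centred in $Z$. Its image lies on a $Z$-wedge $\phi$, and so there is an arc $c$ in $\C^2$ such that $\phi\circ c$ and $\gamma$ have the same image. Let $\nu$ be the normalisation of this image, and write $\gamma=\nu\circ\alpha$ and $\phi\circ c=\nu\circ\beta$. If $N$ is the order of $\beta$, then $\alpha(t^N)=\beta(\kappa(t))$ for some germ $\kappa$. Thus $\gamma(t^N)=\phi(c(\kappa(t)))$. Small general translates of $c\circ\kappa$ avoid the origin, and their images avoid $Z$. So (4) holds.

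Assume (4). Let $\pi\colon W\to X$ be a log resolution which is an isomorphism over $X-Z$. Let $D$ be an exceptional divisor, and let $a$ be its log discrepancy. We must show that $a>0$. Choose coordinates $(t,\lambda)$ at a general point of $D$, with $D=\{t=0\}$ and $\lambda$ in a ball $\Lambda$. Let $\Lambda_N$ be the set of $\lambda$ such that $t\mapsto\pi(t^N,\lambda)$ is movable. These sets are closed by \eqref{l_limit}, and they cover $\Lambda$. By Baire's theorem one of them contains a ball. Let $\Phi(t,s,\lambda)$ be the map given by (1) of \eqref{l_select} for this family.

Let $n=\dim X$ and let $\omega$ be a local generator of $\OO_X(mK_X)$, where $mK_X$ is Cartier. Then $\Phi^*\omega$ is a holomorphic section of $(\Omega^n)^{\otimes m}$ outside $\{t=s=0\}$, and so it is holomorphic everywhere, by Hartogs' theorem. On the other hand, $\pi^*\omega$ has order $m(a-1)$ along $D$. So the restriction of $\Phi^*\omega$ to $\{s=0\}$, which is the pullback of $\pi^*\omega$ under $t\mapsto t^N$, has order $m(Na-1)$ along $t=0$. Thus $a\geq1/N>0$, and (1) holds.
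\end{proof}

\begin{proof}[Proof of \eqref{c_fano}]
Choose $r>0$ such that $L=-r(K_X+\Delta)$ is Cartier. Let $p\colon T\to X$ be the total space of $\OO_X(-L)$, and let $X_0$ be the zero section. Then $(T,p^*\Delta+(1-1/r)X_0)$ is klt, and its log canonical divisor is $\Q$-linearly trivial. The morphism
$$
T\longrightarrow C=\Spec_S\bigoplus_{m\geq0}f_*\OO_X(mL)
$$
is projective and birational. It contracts $X_0$ to a copy of $S$, of codimension at least two, and it is an isomorphism elsewhere. So $C$ is klt with the induced boundary.

Let $Z_C$ be the union of this copy of $S$ and the image of $p^{-1}(Z)$. It has codimension at least two and contains $\Sing C$. Lift each of the given arcs to $T$, as $t$ times a local frame. The images of these lifts in $C$ are centred at $s$ and are not contained in $Z_C$. By \eqref{t_main} they lie on a $Z_C$-wedge. Compose it with the projection $C\dashrightarrow X$.
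\end{proof}

\end{document}
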